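\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}\def\DD{\mathbb{D}}\def\EE{\mathbb{E}}\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cP{\mathcal{P}}
\def\lan{\langle}\def\ran{\rangle}
\def\dint{\textup{d}}\def\ii{\mathrm{i}}\def\eps{\varepsilon}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bfseries Cumulants in a massless phase: low temperature analyticity of the XY model and of $U(1)$ gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
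\maketitle

\begin{abstract}
The free energy of the classical XY model in dimension $d\geq3$ and that of $U(1)$ lattice gauge theory with Wilson action in dimension $d\geq4$ are shown to be analytic at all sufficiently low temperatures. More precisely, in any proper subsector of the right half-plane the partition function has no zeros outside a disc that does not depend on the volume. Cumulant bounds of optimal order and moderate deviations for the energy follow. The proof uses no renormalisation. It reduces the model to the second Wiener chaos with complex variances, where the diagrams are controlled by an operator norm. As an application, the classification of translation-invariant Gibbs states of the XY model is shown to have no exceptional low temperatures.
\end{abstract}

\section{Introduction}

A phase of a lattice system is traditionally understood as a region in which the free energy is analytic. At high temperature, and at low temperature for many models with discrete spins, cluster expansions provide such regions. Much less is known once a continuous symmetry is broken. The basic example is the XY model. It assigns an angle $\theta_x$ to each site of a cube of side $L$ in $\ZZ^d$ and has energy and partition function
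$$
H_L(\theta)=\sum_{\{x,y\}:\,|x-y|=1}\big(1-\cos(\theta_x-\theta_y)\big)\,,\qquad Z_L(\beta)=\int e^{-\beta H_L(\theta)}\,\dint\theta\,.
$$
For $d\geq3$ and large $\beta$ it has long-range order \cite{FSS}, and its free energy has an asymptotic expansion in $1/\beta$ \cite{BFLLS,GO}. Fr\"ohlich and Pfister \cite{FP} classified its translation-invariant Gibbs states at each $\beta$ where the free energy is differentiable. By convexity this leaves out at most countably many values. None of these results excludes a sequence of phase transitions accumulating at zero temperature. Whether the free energy is analytic for large $\beta$ has, as far as we know, remained open. The same question arises for $U(1)$ lattice gauge theory in its Coulomb phase \cite{Guth,FS82}.

In this paper we answer both questions affirmatively. Up to sign, the derivatives of $\log Z_L$ are the cumulants of the energy. So the task is to prove that
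\begin{equation}\label{eq:goal}
|\cum_m(\beta H_L)|\leq m!\,C^mL^d\qquad\text{for all }m\geq1\,,
\end{equation}
with $C$ independent of $m$ and $L$. Related cumulant bounds appear in the work of Schulte and Th\"ale \cite{ST} on Wiener chaos. They write a cumulant as a sum over connected diagrams and bound every diagram, uniformly in its order, by Hilbert space norms of contractions. Absolute summability of the kernels plays no role in this, which makes such bounds suitable for a massless phase.

\medskip

To see this, consider the spin-wave approximation. The rescaled angle differences are replaced by a Gaussian vector $\xi$, whose covariance $P$ is the orthogonal projection onto gradient fields. The entries of $P$ decay like $|x-y|^{-d}$, so its absolute row sums grow like $\log L$ and the usual convergence criteria fail. On the other hand, for a diagonal matrix $S$ the variable $\frac12\lan\xi,S\xi\ran$ is a constant plus an element of the second Wiener chaos. All its diagrams are cycles, and
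$$
\big|\cum_m\big(\tfrac12\lan\xi,S\xi\ran\big)\big|=\tfrac12(m-1)!\,|\tr (SP)^m|\leq C(m-1)!\,\|S\|^mL^d
$$
simply because $\|P\|\leq 1$. Two obstacles separate this from \eqref{eq:goal}.
\begin{itemize}
\item[1.] The first correction to the spin-wave energy is quartic. On the fourth chaos the bounds of \cite{ST} grow like $(m!)^2$, which does not give analyticity.
\item[2.] Angles are periodic. This produces vortices of all sizes, which interact at long range with each other and with the anharmonic terms.
\end{itemize}
We remove both obstacles by returning to the second chaos. Each cluster of anharmonic terms and vortices is written as a mixture of Gaussian perturbations with complex variances. An operator norm estimate controls all such perturbations at once. A new convergence criterion for polymer gases then carries this control over to the mixture.

\medskip

Section \ref{sec:prelim} fixes the notation and Section \ref{sec:results} contains the main results. Sections \ref{sec:XY} and \ref{sec:gauge} apply them to the XY model and to gauge theory. The main results are proved in Section \ref{sec:proofs}.

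\section{Preliminaries}\label{sec:prelim}

Throughout, $k\geq1$ and $d\geq k+2$ are fixed integers. We write $\DD$ for the open unit disc and $\lan x,y\ran=\sum_jx_jy_j$, without complex conjugation. The Euclidean norm is $\|\cdot\|$, while distances in $\RR^d$ refer to the maximum norm.

\paragraph{Cells and forms.}
Let $\Lambda=[0,L]^d$ with an integer $L\geq2$. An $r$-cell is a closed $r$-dimensional unit cube of $\ZZ^d$, with a fixed orientation. Let $E_r$ be the set of $r$-cells contained in $\Lambda$ but not in $\partial\Lambda$. An $r$-form is a function on $E_r$, extended by zero to the cells in $\partial\Lambda$. The exterior derivative of an $r$-form $g$ is the $(r+1)$-form $\nabla g$ obtained by summing $g$ with signs over the faces of a cell. We have $\nabla\nabla=0$, and $g$ is called closed if $\nabla g=0$. We put
$$
E:=E_k\,,\qquad \cF:=\nabla(\RR^{E_{k-1}})\subset\RR^E\,,\qquad N:=\dim\cF\,.
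$$
By the Poincar\'e lemma (Lemma \ref{lem:Poincare} below), $\cF$ is the space of closed $k$-forms and $N=\sum_{r<k}(-1)^{k-1-r}|E_r|$. Since $|E_r|/L^d\to\binom dr$, we get $N/|E|\to k/d$ as $L\to\infty$. In particular, $N$ and $|E|$ are both of order $L^d$.

\paragraph{The model.}
Let $V:\RR\to\RR$ be smooth, even and $2\pi$-periodic, with $V(0)=0$, $V''(0)=1$ and $V>0$ on $(0,\pi]$. For $\theta\in(\RR/2\pi\ZZ)^{E_{k-1}}$ and $\beta\in\CC$ define
$$
H_L(\theta):=\sum_{e\in E}V(\nabla\theta(e))\,,\qquad Z_L(\beta):=\int e^{-\beta H_L(\theta)}\,\dint\theta\,,
$$
where $\dint\theta$ is the normalised Haar measure. For $\beta>0$ the Gibbs measure is $Z_L(\beta)^{-1}e^{-\beta H_L}\dint\theta$. It is standard that the free energy
$$
f(\beta):=\lim_{L\to\infty}|E|^{-1}\log Z_L(\beta)\,,\qquad\beta>0\,,
$$
exists and is unaffected by the boundary condition.

\paragraph{Cumulants and moderate deviations.}
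The $m$th cumulant $\cum_m(F)$ of a bounded random variable $F$ is the $m$th derivative of $\log\EE e^{tF}$ at $t=0$. Under the Gibbs measure, $\cum_m(H_L)=(-1)^m(\log Z_L)^{(m)}(\beta)$. Given $a_L\to\infty$, the sequence $(F_L/a_L)$ satisfies a moderate deviation principle (MDP) if it satisfies a large deviation principle with speed $a_L^2$ and rate function $z^2/2$. The standard normal distribution function is denoted by $\Phi$.

\section{Main results}\label{sec:results}

For $0<\alpha<\pi/2$ and $b>0$ let $\Sigma(\alpha,b):=\{\beta\in\CC:|\arg\beta|<\alpha,\ |\beta|>b\}$.

\begin{theorem}\label{thm:zeros}
For every $\alpha\in(0,\pi/2)$ there are $b_0,C>0$, depending only on $d$, $V$ and $\alpha$, such that for all $L\geq 2$ the function $Z_L$ has no zero in $\Sigma(\alpha,b_0)$. On this set,
$$
Z_L(\beta)=c_L\,\beta^{-N/2}\,e^{\Psi_L(\beta)}\qquad\text{with}\qquad|\Psi_L(\beta)|\leq C\,|E|/|\beta|\,,
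$$
where $c_L>0$ does not depend on $\beta$ and $\Psi_L$ is holomorphic.
\end{theorem}

The functions $|E|^{-1}\log Z_L$ converge for real $\beta$, and by Theorem \ref{thm:zeros} they are locally bounded on $\Sigma(\alpha,b_0)$. Vitali's theorem and Cauchy's estimate thus give the following answer to the question raised above.

\begin{corollary}\label{cor:analytic}
The free energy $f$ extends holomorphically to $\Sigma(\alpha,b_0)$. In particular, it is real analytic on $(b_0,\infty)$. As $\beta\to\infty$,
$$
-f'(\beta)=\frac{k}{2d\beta}+O(\beta^{-2})\qquad\text{and}\qquad\beta^2f''(\beta)=\frac k{2d}+O(\beta^{-1})\,.
$$
\end{corollary}

Our second theorem concerns the fluctuations of the energy under the Gibbs measure. Put $F_L:=(H_L-\EE H_L)/\sqrt{\Var H_L}$.

\begin{theorem}\label{thm:cumulants}
There are constants $\beta_0,L_0,c,C>0$, depending only on $d$ and $V$, such that the following holds for every real $\beta\geq\beta_0$.
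\begin{itemize}
\item[(i)] For all $m\geq1$ and $L\geq2$,
$$
\Big|\cum_m(\beta H_L)-\frac N2\,(m-1)!\Big|\leq C\,2^m\,m!\,\frac{|E|}{\beta}\,.
$$
\item[(ii)] If $a_L\to\infty$ and $a_L/L^{d/2}\to0$, then $(F_L/a_L)$ satisfies a MDP.
\item[(iii)] For $L\geq L_0$, $0\leq z\leq cL^{d/2}$ and either sign,
$$
\bigg|\log\frac{\PP(\pm F_L\geq z)}{1-\Phi(z)}\bigg|\leq C\,\frac{1+z^3}{L^{d/2}}\,.
$$
\end{itemize}
\end{theorem}

The main term in (i) is the cumulant in the spin-wave approximation, which is already of the order \eqref{eq:goal}. The range in (ii) cannot be enlarged, because $|F_L|$ is bounded by a multiple of $L^{d/2}$.

We now compare these results with earlier work. The closest are the renormalisation group analyses of Gaw\c{e}dzki and Kupiainen \cite{GK} and of Brydges and Yau \cite{BY}. They give analyticity for dilute dipole gases and for small perturbations of the real-valued gradient field. Smoothness for a wider class of non-convex gradient models is proved in \cite{ABKM}. These models have no vortices. Vortices are treated in \cite{FS82,KK,DW}, where the aim is long-range order or the decay of correlations. In \cite{DW} the Villain weight is used, for which spin waves and vortices decouple exactly. Balaban's multiscale expansion \cite{Balaban} covers vector models at low temperature, but we are not aware that analyticity in $\beta$ has been derived from it. Zero-free regions without absolute summability have recently been found for mean-field spin glasses \cite{BHLLR}, by averaging over the disorder.

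\begin{remark}
\begin{itemize}
\item[(i)] From \cite{ST} we take the route from cumulants to deviations. Lemma \ref{lem:operator} resembles the control there of diagrams of all orders by Hilbert space norms. The matching number estimates of that paper are not needed here, since on the second chaos only cycles occur.
\item[(ii)] The induction in Lemma \ref{lem:criterion} is modelled on Dobrushin's proof \cite{Dobrushin} of the Koteck\'y--Preiss criterion \cite{KP}. Using Carath\'eodory's inequality to control a complex average goes back to Bohr's theorem on power series and is a theme of the convolution theory in \cite{Ruscheweyh}. Mixtures of Gaussians with complex variances appear in \cite{BFS}, and separation rules depending on the size of a defect appear in \cite{FS81}.
\item[(iii)] The proof uses that $V$ is even, that the symmetry group is abelian and that $d\geq k+2$. It does not cover the planar XY model, external fields or the $O(n)$ models with $n\geq3$. The threshold $b_0$ is not claimed to be close to the critical point.
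\end{itemize}
\end{remark}

\section{Application to the XY model}\label{sec:XY}

Take $k=1$ and $V(t)=1-\cos t$. Then $\theta$ lives on the sites, $E$ consists of the edges, and we recover the model of the introduction with $\theta=0$ on $\partial\Lambda$.

Fr\"ohlich and Pfister \cite{FP}, extending \cite{MMP}, proved the following alternative at every $\beta$ where $f$ is continuously differentiable. Either there is only one translation-invariant Gibbs state, or the extremal translation-invariant Gibbs states are exactly the rotations of one of them. We can now remove the hypothesis at low temperature.

\begin{theorem}
Let $d\geq3$. There is $\beta_0=\beta_0(d)$ such that the free energy of the XY model on $\ZZ^d$ is real analytic on $(\beta_0,\infty)$. For every $\beta>\beta_0$ the extremal translation-invariant Gibbs states form one non-trivial orbit of the rotation group.
\end{theorem}
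\begin{proof}
Analyticity is Corollary \ref{cor:analytic}, so the alternative holds for all large $\beta$. For large $\beta$ there is long-range order \cite{FSS}, which rules out a unique translation-invariant state.
\end{proof}

\section{Application to lattice gauge theory}\label{sec:gauge}

Take $k=2$ and $V(t)=1-\cos t$. Now $\theta$ lives on the edges, $E$ consists of the plaquettes and $H_L$ is the Wilson action. For $d\geq4$ and large $\beta$ the theory is in its Coulomb phase \cite{Guth,FS82}. For a translation-invariant Gibbs state, the mean plaquette action is the expectation of $1-\cos\nabla\theta(e)$, averaged over the $\binom d2$ directions of the plaquette $e$.

\begin{theorem}
Let $d\geq4$. There is $\beta_0=\beta_0(d)$ such that the free energy of $U(1)$ lattice gauge theory with Wilson action is real analytic on $(\beta_0,\infty)$. For $\beta>\beta_0$ all translation-invariant Gibbs states have the same mean plaquette action. It is an analytic function of $\beta$ and equals $(d\beta)^{-1}+O(\beta^{-2})$.
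\end{theorem}
\begin{proof}
Translation-invariant Gibbs states are tangent functionals to the pressure \cite[Chapter 16]{Georgii}. Hence the mean plaquette action is $-f'(\beta)$ wherever this derivative exists, and Corollary \ref{cor:analytic} applies.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Our main tool is a criterion for polymer gases whose weights need not factorise. It asks for no decay of the interaction between polymers, only for holomorphic dependence on auxiliary variables.

Let $\cP$ be a finite set of polymers, each with a size $|X|\geq1$. Let $\sim$ be a symmetric relation on $\cP$, called compatibility, with $X\not\sim X$. A \emph{family} is a set of pairwise compatible polymers. A \emph{state} of $X$ is a pair $\eta=(\ell,z)$. Here the label $\ell$ belongs to a measurable space attached to $X$, and $z=(z_j)$ is a vector of \emph{disc variables} $z_j\in\DD$, whose length depends only on $X$. Put
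$$
h(\eta):=\prod_j\frac{1+|z_j|}{1-|z_j|}\,.
$$
A \emph{configuration} $\omega$ is a family together with a state for each of its members. Let $G$ be a measurable, nowhere vanishing complex function of the configuration that is holomorphic in the disc variables. We assume that
\begin{itemize}
\item[(G1)] $G(\omega\cup\eta)=G(\omega)$ if all disc variables of the added state $\eta$ are zero;
\item[(G2)] $|\partial_z\log G(\omega)|\leq(1-|z|^2)^{-1}$ for every disc variable $z$ of $\omega$.
\end{itemize}
For each $X$ let $\lambda_X$ be a complex measure on its states, and put $\tau_X:=2e^{|X|}\int h^2\,\dint|\lambda_X|$. For $\cA\subset\cP$ call $\omega$ admissible if its polymers are compatible with all members of $\cA$. In that case define
$$
\Xi(\cA,\omega):=\sum_{\text{families }\Gamma\subset\cA}\int G(\omega\cup\omega')\prod_{X\in\Gamma}\lambda_X(\dint\omega'_X)\,.
$$

\begin{lemma}\label{lem:criterion}
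Suppose that $\tau_X\leq1/2$ and $\sum_{Y\not\sim X}\tau_Y\leq|X|/4$ for all $X\in\cP$. Then $\Xi(\cP,\emptyset)\neq0$ and
$$
\big|\log|\Xi(\cP,\emptyset)/G(\emptyset)|\big|\leq\sum_{X\in\cP}\tau_X\,.
$$
\end{lemma}
\begin{proof}
Integrating (G2) along radii and using (G1) gives
\begin{equation}\label{eq:ratio}
|G(\omega\cup\eta)|\leq h(\eta)\,|G(\omega)|\,.
\end{equation}
So the integrals defining $\Xi(\cA,\omega)$ converge absolutely and locally uniformly in the disc variables of $\omega$. Hence $\Xi(\cA,\cdot)$ is holomorphic in them, and it satisfies (G1). For a disc variable $z$ of $\omega$ and $|\sigma|=1$ let
$$
\varphi(\cA,\omega):=(1-|z|^2)^{-1}+\sigma\,\partial_z\log\Xi(\cA,\omega)\,.
$$
We prove the following by induction on $|\cA|$, for all admissible $\omega$, all $z$ and $\sigma$, and all $X\in\cA$.
\begin{itemize}
\item[(a)] $\Xi(\cA,\omega)\neq0$ and $\re\varphi(\cA,\omega)\geq0$.
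\item[(b)] $|\Xi(\cA,\omega)/\Xi(\cA\setminus\{X\},\omega)-1|\leq\tau_X/2$.
\item[(c)] $|\varphi(\cA,\omega)-\varphi(\cA\setminus\{X\},\omega)|\leq\tau_X\re\varphi(\cA\setminus\{X\},\omega)$.
\end{itemize}
Since $\sigma$ is arbitrary, (a) says that $\Xi(\cA,\cdot)$ satisfies (G2), and therefore \eqref{eq:ratio}. The case $\cA=\emptyset$ holds by assumption.

For $t\geq1$ and $\re v\geq0$ write $v\to_tw$ if $|w-v|\leq(t-1)\re v$. This implies $\re w\leq t\re v$, so $v\to_tw\to_{t'}w'$ implies $v\to_{tt'}w'$. If $g$ is holomorphic on $\DD$ with $\re g\geq0$, Carath\'eodory's inequality $|g^{(j)}(0)|\leq2\,j!\re g(0)$, $j\geq1$, yields
\begin{equation}\label{eq:Cara}
g(0)\to_tg(w)\qquad\text{with}\quad t=\frac{1+|w|}{1-|w|}\,.
\end{equation}

Fix $X\in\cA$, and put $\cA':=\cA\setminus\{X\}$ and $\cA'':=\{Y\in\cA:Y\sim X\}\subset\cA'$. We pass from $\cA'$ to $\cA''$ by removing one polymer $Y$ at a time. By (b), each removal multiplies $|\Xi|$ by at most $(1-\tau_Y/2)^{-1}\leq e^{\tau_Y}$. By (c), the old and the new value of $\varphi$ are related by $\to_t$ with $t=(1-\tau_Y)^{-1}\leq e^{2\tau_Y}$. Thus
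$$
|\Xi(\cA'',\omega)|\leq e^{|X|/4}\,|\Xi(\cA',\omega)|\qquad\text{and}\qquad\varphi(\cA',\omega)\to_{e^{|X|/2}}\varphi(\cA'',\omega)\,.
$$
Let $\eta$ be a state of $X$. Then $\omega\cup\eta$ is admissible for $\cA''$. By (a), $\varphi(\cA'',\omega\cup\eta)$ is a holomorphic function of the disc variables of $\eta$ with non-negative real part. It equals $\varphi(\cA'',\omega)$ when they vanish. Applying \eqref{eq:Cara} to one variable after the other, we obtain
\begin{equation}\label{eq:diff}
|\varphi(\cA'',\omega\cup\eta)-\varphi(\cA',\omega)|\leq h(\eta)\,e^{|X|/2}\re\varphi(\cA',\omega)\,.
\end{equation}
Moreover, $R(\eta):=\Xi(\cA'',\omega\cup\eta)/\Xi(\cA',\omega)$ satisfies $|R(\eta)|\leq h(\eta)e^{|X|/4}$.

Splitting the families according to whether they contain $X$ gives
$$
\Xi(\cA,\omega)=\Xi(\cA',\omega)\Big(1+\int R\,\dint\lambda_X\Big)\,.
$$
The integral has modulus at most $\tau_X/2\leq1/4$. This proves (b) and $\Xi(\cA,\omega)\neq0$. Differentiating the same identity in $z$ gives
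$$
\varphi(\cA,\omega)-\varphi(\cA',\omega)=\frac{\int R(\eta)\big(\varphi(\cA'',\omega\cup\eta)-\varphi(\cA',\omega)\big)\,\lambda_X(\dint\eta)}{1+\int R\,\dint\lambda_X}\,.
$$
By \eqref{eq:diff} the modulus of this is at most $\frac43e^{3|X|/4}\int h^2\,\dint|\lambda_X|\cdot\re\varphi(\cA',\omega)$, which proves (c). Since $\tau_X\leq1$, (c) implies $\re\varphi(\cA,\omega)\geq0$, and the induction is complete. The lemma follows by applying (b) once for each polymer.
\end{proof}

We turn to the geometry of our polymers. From now on $c,C>0$ denote constants that depend only on $d$, $V$ and $\alpha$ and may change from line to line. We first record a quantitative form of the discrete Poincar\'e lemma.

\begin{lemma}\label{lem:Poincare}
Let $B$ be a $d$-dimensional lattice box with sides at most $l$. Let $\Theta$ be a union of facets of $B$ that either equals $\partial B$ or contains no two opposite facets. If $1\leq r<d$ and $g$ is a closed $r$-form on $B$ vanishing on $\Theta$, then $g=\nabla g'$ for a form $g'$ vanishing on $\Theta$ with $\|g'\|_\infty\leq d\,l^d\|g\|_\infty$. If $g$ is integer-valued, so is $g'$.
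\end{lemma}
\begin{proof}
The complex of forms vanishing on $\Theta$ is a tensor product of $d$ complexes on intervals, in each of which $0$-forms must vanish at none, one or both of the endpoints. On the $i$th interval let $K_i$ sum a $1$-form starting from one endpoint. We start from a constrained endpoint if there is one, and reset the value at the other endpoint to zero if both are constrained. Then $\nabla K_i+K_i\nabla=1-\pi_i$, where the chain map $\pi_i$ is, in the three cases, supported in degree $0$, zero, or supported in degree $1$. All these operators preserve integrality and have maximum norm at most $l$. With the usual signs,
$$
K:=\sum_i\pm\,\pi_1\otimes\cdots\otimes\pi_{i-1}\otimes K_i\otimes1\otimes\cdots\otimes1
$$
satisfies $\nabla K+K\nabla=1-\pi_1\otimes\cdots\otimes\pi_d$. Under either assumption on $\Theta$ the last term vanishes in degree $r$. Take $g'=Kg$.
\end{proof}

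Call two cells of $E$ adjacent if their distance is at most $1$. The \emph{components} of a subset of $E$ refer to this adjacency. Two connected sets $A,A'\subset E$ are \emph{close} if
$$
\dist(A,A')\leq6\min(|A|,|A'|)\,.
$$
A \emph{polymer} is a non-empty set $X\subset E$ whose components form a connected graph under closeness. Its size $|X|$ is its number of cells. Two polymers are compatible if no component of one is close to a component of the other. Every subset of $E$ is the union of exactly one family.

Choose a rooted spanning tree on the components of a polymer $X$, and join each component $A$ other than the root to its parent by at most $6|A|$ cells. This places $X$ inside a connected set of at most $7|X|$ cells. The usual bound on the number of connected sets therefore gives, for every $e\in E$,
\begin{equation}\label{eq:count}
\#\{X:|X|=m,\ \dist(X,e)\leq6m\}\leq C^m\,.
\end{equation}

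For a $(k+1)$-form $q$, the cells on which $q\neq0$ are its \emph{vortex cells}, and $E(q)$ is the set of their faces in $E$. Each vortex cell has a face in $E$, since $L\geq2$. Suppose that $q$ is closed and $E(q)\subset Y\subset E$. For a component $A$ of $Y$ let $q_A$ be the restriction of $q$ to the cells with a face in $A$. Any two $k$-cells lying in a common $(k+2)$-cell are adjacent. Hence $q=\sum_Aq_A$, and each $q_A$ is closed.

The definition of closeness ensures that no polymer is linked with the vortices of a compatible one. The next lemma makes this quantitative.

\begin{lemma}\label{lem:unlink}
Let $\Gamma$ be a family and $X\in\Gamma$. Let $q$ be a closed $(k+1)$-form with $E(q)\subset X$ and $\|q\|_\infty\leq2(k+1)$. Then there is a $k$-form $n$ with $\nabla n=q$ and $\|n\|\leq C^{|X|}$ that vanishes on all other polymers of $\Gamma$ and outside $\widehat X:=\{e\in E:\dist(X,e)\leq6|X|\}$.
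\end{lemma}
\begin{proof}
For a connected set $A$ let $B(A)$ be the set of points of $\Lambda$ within distance $2$ of the smallest box containing $A$. The diameter of $A$ is less than $2|A|$. So $B(A)$ has sides at most $5|A|$, and its points lie within distance $3|A|$ of $A$.

Let $A$ be a component of $X$. The form $q_A$ vanishes outside $B(A)$ and on $\partial B(A)$. As $k+1<d$, Lemma \ref{lem:Poincare} gives $n_A$ with $\nabla n_A=q_A$ and $\|n_A\|_\infty\leq C|A|^d$, also vanishing outside $B(A)$ and on $\partial B(A)$.

Suppose that a component $A'$ of another polymer of $\Gamma$ meets $B(A)$. Then $\dist(A,A')\leq3|A|$, and compatibility forces $|A'|<|A|$ and $\dist(A,A')>6|A'|$. Thus $B(A')$ is disjoint from $A$ and contains no vortex cell of $q_A$, so $n_A$ is closed on $B(A')$. Also $L>6|A'|$, so $B(A')\cap\partial\Lambda$ contains no two opposite facets of $B(A')$. By Lemma \ref{lem:Poincare}, we have $n_A=\nabla g_{A'}$ on $B(A')$, where $g_{A'}$ vanishes on $\partial\Lambda$ and $\|g_{A'}\|_\infty\leq C|A|^{2d}$.

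Keep the values of $g_{A'}$ on the faces of the cells of $A'$ and set all other values to zero. Then $\nabla g_{A'}$ still agrees with $n_A$ on $A'$. It is supported on cells touching $A'$, so it vanishes on every other component. Therefore $n_A-\sum_{A'}\nabla g_{A'}$ vanishes on all other polymers and outside $\widehat X$, and it is bounded by $C|A|^{2d}$. Summing over $A$ gives $n$.
\end{proof}

Next we expand the partition function. Fix $\beta$ with $|\arg\beta|\leq\alpha$ and $b:=|\beta|\geq1$, and put $\zeta:=\beta/b$. Choose smooth even functions $\chi,\chi_0:\RR\to[0,1]$ that equal $1$ near $0$, such that
$$
\operatorname{supp}\chi\subset[-4,4]\,,\qquad\sum_{j\in\ZZ}\chi(\,\cdot+2\pi j)=1\,,\qquad\operatorname{supp}\chi_0\subset\Big(-\frac\pi{k+1},\frac\pi{k+1}\Big)\,.
$$
There is $c_0\in(0,1/2]$ with $V(t)\geq c_0t^2$ for $|t|\leq4$. Put $\kappa_0:=c_0\cos\alpha$ and $U(t):=\chi(t/\sqrt b)\,e^{-\beta V(t/\sqrt b)}$. Define the even functions
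\begin{align*}
r_*(t)&:=\big(U(t)-e^{-\zeta t^2/2}\big)\,e^{\kappa_0t^2/2}\,,\\
r_0(t)&:=\chi_0(t/\sqrt b)\,U(t)\,e^{\kappa_0t^2/2}\,,\qquad r_1(t):=\big(1-\chi_0(t/\sqrt b)\big)\,U(t)\,e^{\kappa_0t^2/2}\,.
\end{align*}
We write $r(t)=\int e^{\ii ut}\,\widehat r(u)\,\dint u$ and $\|r\|_\circ:=\int(1+|u|)^{10}|\widehat r(u)|\,\dint u$.

\begin{lemma}\label{lem:small}
We have $\|r_*\|_\circ\leq C/b$, $\|r_0\|_\circ\leq C$ and $\|r_1\|_\circ\leq Ce^{-cb}$.
\end{lemma}
\begin{proof}
It suffices to bound the $L^1$-norms of the derivatives of order at most $12$. Let $v(t):=bV(t/\sqrt b)-t^2/2$. Since $V$ is even, Taylor's theorem bounds $v$ and these derivatives of $v$ by $C(1+|t|)^4/b$ for $|t|\leq4\sqrt b$. On this interval,
$$
e^{-\beta V(t/\sqrt b)}-e^{-\zeta t^2/2}=-\zeta v(t)\int_0^1e^{-\zeta(t^2/2+yv(t))}\,\dint y\,,
$$
and all three exponentials have modulus at most $e^{-\kappa_0t^2}$. After multiplication by $e^{\kappa_0t^2/2}$ a Gaussian factor remains, which absorbs the polynomials produced by differentiation. The cut-offs differ from $1$ only where $|t|\geq c\sqrt b$, and this region contributes at most $Ce^{-cb}$. The three bounds follow.
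\end{proof}

For a closed $(k+1)$-form $q$ let $\cF(q):=\{\xi\in\RR^E:\nabla\xi=2\pi\sqrt b\,q\}$. This is a translate of $\cF$, and $\dint\xi$ denotes $(2\pi)^{-N/2}$ times Lebesgue measure on it. The map $\theta\mapsto\nabla\theta$ sends Haar measure to the Haar measure of the torus $\cF/(\cF\cap2\pi\ZZ^E)$. For $\phi$ in this torus,
$$
\prod_{e\in E}e^{-\beta V(\phi_e)}=\sum_{n\in\ZZ^E}\prod_{e\in E}U\big(\sqrt b\,(\phi_e+2\pi n_e)\big)\,.
$$
Group the $n$ according to $q=\nabla n$, unfold the torus and rescale. This yields
\begin{equation}\label{eq:unfold}
Z_L(\beta)=c_L\,b^{-N/2}\sum_q\int_{\cF(q)}\prod_{e\in E}U(\xi_e)\,\dint\xi\,,
\end{equation}
with $c_L>0$ independent of $\beta$. By Lemma \ref{lem:Poincare}, $q$ runs over all closed integer-valued $(k+1)$-forms.

A $(k+1)$-cell has $2(k+1)$ faces, so only forms with $\|q\|_\infty\leq2(k+1)$ contribute to \eqref{eq:unfold}. We insert
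$$
U(t)=e^{-\zeta t^2/2}+r_*(t)\,e^{-\kappa_0t^2/2}\quad\text{for }e\notin E(q)\,,\qquad U(t)=\big(r_0(t)+r_1(t)\big)\,e^{-\kappa_0t^2/2}\quad\text{for }e\in E(q)\,,
$$
and multiply out. If all faces in $E$ of some vortex cell $p$ carry $r_0$, the term vanishes. Indeed, on its support we would have $|\nabla\xi(p)|<2\pi\sqrt b$.

Accordingly, a \emph{decoration} of a polymer $X$ is a pair $(q,\mathsf t)$ of the following kind. The form $q$ is closed and integer-valued, with $E(q)\subset X$ and $\|q\|_\infty\leq2(k+1)$. The map $\mathsf t:X\to\{*,0,1\}$ equals $*$ exactly on $X\setminus E(q)$, and it equals $1$ on at least one face of each vortex cell. The remaining terms of the expansion correspond bijectively to families of decorated polymers.

A \emph{label} of $X$ is a pair $\ell=(q,u)$ with $q$ as above and $u\in\RR^X\subset\RR^E$. Let $\rho_X$ be the complex measure on labels given, for each $q$, by
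$$
\sum_{\mathsf t}\prod_{e\in X}\widehat r_{\mathsf t(e)}(u_e)\,\dint u_e\,,
$$
where the sum runs over the $\mathsf t$ for which $(q,\mathsf t)$ is a decoration. This measure is invariant under $\ell\mapsto-\ell$.

Consider a family $\Gamma$ with labels $(q_X,u_X)$, and a diagonal matrix $\kappa=(\kappa_e)_{e\in E}$ with $\re\kappa_e>0$. For $x\in\RR^\Gamma$ put $q(x):=\sum_Xx_Xq_X$ and $u(x):=\sum_Xx_Xu_X$. Gaussian integration gives
\begin{equation}\label{eq:defM}
\int_{\cF(q(x))}\exp\Big(-\tfrac12\lan\xi,\kappa\xi\ran+\ii\lan u(x),\xi\ran\Big)\,\dint\xi=(\det\kappa_\cF)^{-1/2}\,e^{-\frac12\lan x,Mx\ran}\,.
\end{equation}
Here $\kappa_\cF$ is the restriction of the form $\kappa$ to $\cF$, and the identity defines a complex symmetric matrix $M$ indexed by $\Gamma$. Fourier inversion turns each term of our expansion into an integral of \eqref{eq:defM} at $x=(1,\ldots,1)$. By the symmetry of each $\rho_X$ we may average over signs, so that
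\begin{equation}\label{eq:expansion}
Z_L(\beta)=c_L\,b^{-N/2}\sum_\Gamma\int(\det\kappa_\cF)^{-1/2}\;2^{-|\Gamma|}\sum_{x\in\{\pm1\}^\Gamma}e^{-\frac12\lan x,Mx\ran}\prod_{X\in\Gamma}\rho_X(\dint\ell_X)\,.
\end{equation}
In this formula $\kappa_e=\kappa_0$ on the polymers of $\Gamma$, and $\kappa_e=\zeta$ elsewhere.

\medskip

We will replace the signs in \eqref{eq:expansion} by Gaussian variables with variances $s_X$. With $S:=\operatorname{diag}(s_X)$, the diagram formula on the second chaos reads, for small $S$,
$$
\log\EE\, e^{-\frac12\lan x,Mx\ran}=\sum_{m\geq1}\frac{(-1)^m}{2m}\tr(SM)^m=-\frac12\log\det(I+SM)\,.
$$
The following Hilbert space estimate controls this sum of diagrams and its analytic continuation. Let $D$ be the open disc with diameter $[\kappa_0/2,T]$, where $T$ is so large that $D$ contains $\kappa_0$ and the arc $\{e^{\ii y}:|y|\leq\alpha\}$. For a label $(q_X,u_X)$ put $b_X:=b$ if $q_X\neq0$, and $b_X:=1$ otherwise. Define
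\begin{equation}\label{eq:eps}
\eps_X:=C_1^{-|X|}\,b_X^{-1}\,(1+\|u_X\|)^{-2}\,.
\end{equation}

\begin{lemma}\label{lem:operator}
There is a constant $C_1=C_1(d,V,\alpha)\geq1$ such that, for every labelled family $\Gamma$, all $\kappa\in D^E$ and all $x\in\CC^\Gamma$,
\begin{equation}\label{eq:operator}
\sum_{X\in\Gamma}\eps_X\,|(Mx)_X|^2\leq\re\lan\bar x,Mx\ran\,.
\end{equation}
Consequently, $\det(I+tSM)\neq0$ whenever $t\in[0,1]$ and $\re s_X>-\eps_X$ for all $X$. Moreover, $\det\kappa_\cF\cdot\det(I+SM)$ is an affine function of each single variable $\kappa_e$ and $s_X$.
\end{lemma}
\begin{proof}
Let $n_X$ be the form given by Lemma \ref{lem:unlink} for $q_X$, with $n_X=0$ if $q_X=0$. Put $w_X:=2\pi\sqrt b\,n_X$ and $w(x):=\sum_Xx_Xw_X$. The exponent on the left of \eqref{eq:defM} is $-Q/2$, where
$$
Q(\phi,x):=\lan\xi,\kappa\xi\ran-2\ii\lan u(x),\xi\ran\,,\qquad\xi=\phi+w(x)\,,\quad\phi\in\cF\,.
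$$
Thus $M$ is the Schur complement of the $\phi$-block of $Q$.

For complex $x$, let $\xi$ from now on denote the unique element of $w(x)+\cF+\ii\cF$ for which $\kappa\xi-\ii u(x)$ is orthogonal to $\cF$. This is the critical point of $Q$ in $\phi$. Differentiating $Q$ in $x_X$ at this point gives
\begin{equation}\label{eq:Mx}
(Mx)_X=\lan w_X,\kappa\xi-\ii u(x)\ran-\ii\lan u_X,\xi\ran\,.
\end{equation}
Multiply by $\bar x_X$ and sum. By orthogonality we may replace $w(\bar x)$ by $\bar\xi$, and we find
$$
\lan\bar x,Mx\ran=\lan\bar\xi,\kappa\xi\ran-\ii\big(\lan\bar\xi,u(x)\ran+\lan u(\bar x),\xi\ran\big)\,.
$$
The bracket is real. Hence
\begin{equation}\label{eq:coercive}
\re\lan\bar x,Mx\ran=\sum_{e\in E}\re\kappa_e\,|\xi_e|^2\geq\frac{\kappa_0}2\,\|\xi\|^2\,.
\end{equation}

Since $w_X$ vanishes on the other polymers, $\lan w_X,u(x)\ran=x_X\lan w_X,u_X\ran$. If $q_X\neq0$, choose a vortex cell $p$ of $q_X$. Its faces in $E$ belong to $X$, and $\nabla\xi(p)=2\pi\sqrt b\,x_Xq_X(p)$. Therefore $\sqrt b\,|x_X|\leq C\max_{e\in X}|\xi_e|$. Applying the Cauchy--Schwarz inequality to each term of \eqref{eq:Mx}, we get in all cases
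$$
|(Mx)_X|^2\leq C^{|X|}\,b_X\,(1+\|u_X\|)^2\sum_{e\in\widehat X}|\xi_e|^2\,.
$$
By \eqref{eq:count}, the left-hand side of \eqref{eq:operator} is thus at most $\|\xi\|^2\sum_{m\geq1}(C/C_1)^m$. Together with \eqref{eq:coercive} this proves \eqref{eq:operator} for large $C_1$.

Inequality \eqref{eq:operator} also holds for $tM$ with $t\in[0,1]$. Suppose that $x+Sy=0$ with $y=tMx$. If $y\neq0$, then
$$
\re\lan\bar x,y\ran=-\sum_X\re s_X\,|y_X|^2<\sum_X\eps_X|y_X|^2\,,
$$
a contradiction. So $y=0$ and $x=0$, which shows that $I+tSM$ is invertible. Finally, in terms of the blocks of $Q$,
$$
\det\kappa_\cF\cdot\det(I+SM)=\det\begin{pmatrix}Q_{\phi\phi}&Q_{\phi x}\\ SQ_{x\phi}&I+SQ_{xx}\end{pmatrix}.
$$
Each $s_X$ enters one row of this matrix, and each $\kappa_e$ enters through a matrix of rank one. So the determinant is affine in each of them.
\end{proof}

Lemma \ref{lem:operator} allows variances whose real part is only slightly negative. This is enough to represent a random sign, at a cost that is merely polynomial in $1/\eps_X$.

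\begin{lemma}\label{lem:mixture}
For $0<\eps\leq1$ there is a complex measure $\mu_\eps$ of total variation at most $6/\eps$, supported in the closed disc with diameter $[-\eps/2,1/2]$, such that in the situation of Lemma \ref{lem:operator}
\begin{equation}\label{eq:mixture}
2^{-|\Gamma|}\sum_{x\in\{\pm1\}^\Gamma}e^{-\frac12\lan x,Mx\ran}=\int\det(I+SM)^{-1/2}\prod_{X\in\Gamma}\mu_{\eps_X}(\dint s_X)\,.
\end{equation}
The root is the holomorphic branch that equals $1$ at $S=0$.
\end{lemma}
\begin{proof}
Consider the Hankel contour that runs from $-\infty$ to $-1/\eps$ below the negative axis, then anticlockwise around the circle with diameter $[-1/\eps,1]$, and back to $-\infty$ above the axis. Let $\mu_\eps$ be the image of the measure $\frac{\sqrt\pi}{2\pi\ii}\,e^yy^{-1/2}\,\dint y$ on this contour under $y\mapsto1/(2y)$. Its support is as claimed. On the contour $|y|\geq1$ and $\re y\leq1$, so its total variation is at most $(2\pi e/\eps+1)/(2\sqrt\pi)\leq6/\eps$. Hankel's formula for the reciprocal gamma function gives
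\begin{equation}\label{eq:moments}
(2j-1)!!\int s^j\,\mu_\eps(\dint s)=1\,,\qquad j\geq0\,.
\end{equation}

Replace $M$ by $tM$ in \eqref{eq:mixture}. By Lemma \ref{lem:operator} and compactness, both sides are holomorphic in $t$ on a neighbourhood of $[0,1]$. So it suffices to compare their Taylor series at $t=0$.

For positive $s_X$ and small $t$, the function $\det(I+tSM)^{-1/2}$ is the expectation of $e^{-t\lan x,Mx\ran/2}$ for independent centred Gaussian variables $x_X$ with variances $s_X$. Its $m$th Taylor coefficient is a polynomial in the $s_X$. It arises from $(-\lan x,Mx\ran/2)^m/m!$ on replacing odd powers of $x_X$ by $0$ and $x_X^{2j}$ by $(2j-1)!!\,s_X^j$. This description remains valid for complex $s_X$. By \eqref{eq:moments}, integration turns each $(2j-1)!!\,s_X^j$ into $1$, which is the corresponding moment of a random sign.
\end{proof}

We now have all the ingredients for the proof of our first theorem.

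\begin{proof}[Proof of Theorem \ref{thm:zeros}]
We bring \eqref{eq:expansion} into the form required by Lemma \ref{lem:criterion}. A state of a polymer $X$ consists of a label, of values $\kappa_e\in D$ for $e\in X$, and of a value $s_X$ with $\re s_X>-\eps_X$. The disc variables are the images of the $\kappa_e$ under a fixed M\"obius map of $D$ onto $\DD$ that sends $\zeta$ to $0$, together with $s_X/(s_X+2\eps_X)$. For a configuration $\omega$ put $\kappa_e=\zeta$ outside its polymers, and let
$$
G(\omega):=(\det\kappa_\cF)^{-1/2}\det(I+SM)^{-1/2}\,.
$$
By Lemma \ref{lem:operator} this function is holomorphic and has no zeros. We have $G(\emptyset)=\zeta^{-N/2}$.

If the disc variables of $X$ vanish, then $s_X=0$ and $\kappa=\zeta$ on $X$. Setting $x_X=0$ in \eqref{eq:defM} shows that $G$ is then unchanged when $X$ is deleted. This is (G1).

For (G2), let $w$ be one of the variables $\kappa_e$ and $s_X$, and let $\Omega$ be the disc or half-plane in which it varies. The function $G^{-2}$ is affine in $w$ and has no zero in $\Omega$. Hence $|\partial_w\log G|\leq1/(2\dist(w,\partial\Omega))$, where the distance is now Euclidean. A M\"obius map $z\mapsto w$ of $\DD$ onto $\Omega$ satisfies $(1-|z|^2)\,|w'(z)|\leq2\dist(w,\partial\Omega)$, and (G2) follows.

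Let $\lambda_X$ be the measure on states under which the label is distributed according to $\rho_X$, all $\kappa_e$ equal $\kappa_0$, and $s_X$ is distributed according to $\mu_{\eps_X}$. By \eqref{eq:expansion} and Lemma \ref{lem:mixture},
\begin{equation}\label{eq:ZXi}
Z_L(\beta)=c_L\,\beta^{-N/2}\;\Xi(\cP,\emptyset)/G(\emptyset)\,.
\end{equation}

It remains to estimate $\tau_X$. The disc variable corresponding to $\kappa_0$ stays in a compact subset of $\DD$, uniformly in $\zeta$. For $s$ in the support of $\mu_\eps$ and $z=s/(s+2\eps)$,
$$
1-|z|^2=\frac{4\eps\,(\re s+\eps)}{|s+2\eps|^2}\geq c\,\eps^2\,.
$$
So $h\leq C^{|X|}\eps_X^{-2}$ on the support of $\lambda_X$. Using \eqref{eq:eps} and $1+\|u\|\leq\prod_e(1+|u_e|)$, we obtain
$$
\tau_X\leq C^{|X|}\int\eps_X^{-5}\,\dint|\rho_X|\leq C^{|X|}\sum_{(q,\mathsf t)}b_X^5\prod_{e\in X}\|r_{\mathsf t(e)}\|_\circ\,.
$$
There are at most $C^{|X|}$ decorations. Every cell of $E(q)$ is equal or adjacent to one with $\mathsf t=1$, so at least $c\,|E(q)|$ cells have $\mathsf t=1$. By Lemma \ref{lem:small}, for $q\neq0$,
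$$
b^5\prod_{e\in E(q)}\|r_{\mathsf t(e)}\|_\circ\leq b^5\big(Ce^{-cb}\big)^{|E(q)|}\leq(C/b)^{|E(q)|}\,.
$$
Every other cell of $X$ contributes at most $C/b$. Consequently $\tau_X\leq(C/b)^{|X|}$.

If $Y\not\sim X$, then $\dist(Y,e)\leq6|Y|$ for some $e\in X$. By \eqref{eq:count}, for large $b$,
$$
\sum_{Y\not\sim X}\tau_Y\leq|X|\sum_{m\geq1}(C/b)^m\leq\frac{C|X|}b\qquad\text{and}\qquad\sum_{X\in\cP}\tau_X\leq\frac{C|E|}b\,.
$$
Thus Lemma \ref{lem:criterion} applies once $b$ exceeds a constant $b_0$. In view of \eqref{eq:ZXi}, $Z_L$ has no zero in the simply connected set $\Sigma(\alpha,b_0)$. Let $\Psi_L$ be the holomorphic logarithm of $c_L^{-1}\beta^{N/2}Z_L(\beta)$ that is real on the real axis. The same lemma gives $|\re\Psi_L(\beta)|\leq C|E|/|\beta|$.

To bound $\Psi_L$ itself, apply what we have proved with a larger angle and increase $b_0$. Then the bound on $\re\Psi_L$ holds on a disc of radius $c|\beta|$ around each $\beta\in\Sigma(\alpha,b_0)$, and Schwarz's integral formula gives $|\Psi_L'(\beta)|\leq C|E|/|\beta|^2$. Integrating along the circular arc from $|\beta|$ to $\beta$ completes the proof.
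\end{proof}

For the last proof we need the following results of the method of cumulants. They are taken from \cite[Theorem 1.1]{DE} and \cite[Chapter 2]{SS}, in the form recorded in \cite{ST}.

\begin{lemma}\label{lem:method}
Let $F_L$ be centred random variables with variance $1$ such that $|\cum_m(F_L)|\leq m!/\Delta_L^{m-2}$ for all $m\geq3$. If $a_L\to\infty$ and $a_L/\Delta_L\to0$, then $(F_L/a_L)$ satisfies a MDP. Moreover, there are absolute constants $c_1,c_2,c_3>0$ such that for $\Delta_L\geq c_1$ and $0\leq z\leq c_2\Delta_L$,
$$
\bigg|\log\frac{\PP(\pm F_L\geq z)}{1-\Phi(z)}\bigg|\leq c_3\,\frac{1+z^3}{\Delta_L}\,.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:cumulants}]
Apply Theorem \ref{thm:zeros} with $\alpha=\pi/3$. For real $\beta>2b_0$, the closed disc of radius $\beta/2$ around $\beta$ lies in $\Sigma(\alpha,b_0)$. We have
$$
\cum_m(\beta H_L)=\frac N2\,(m-1)!+(-\beta)^m\,\Psi_L^{(m)}(\beta)\,,
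$$
so Cauchy's estimate gives (i). Since $N$ and $|E|$ are of order $L^d$, part (i) with $m=2$ shows that $\Var(\beta H_L)\geq cL^d$ for large $\beta$. For $m\geq3$ it then yields
$$
|\cum_m(F_L)|\leq C\,2^m\,m!\,L^d\,(cL^d)^{-m/2}\leq m!/\Delta_L^{m-2}\,,
$$
where $\Delta_L$ is a small constant multiple of $L^{d/2}$. Parts (ii) and (iii) follow from Lemma \ref{lem:method}.
\end{proof}

\end{document}
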